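\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dvol}{\,\mathrm{dvol}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}[1]{\left\langle #1 \right\rangle}

\title[The Cohn-Vossen inequality]{The total curvature of some complete
positively curved metrics: failure of the Cohn-Vossen inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For complete manifolds of nonnegative sectional curvature, the Cohn-Vossen
inequality is known up to dimension six. We show that it fails in every
sufficiently large even dimension $m$. There is a constant $\gamma>0$ such that
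every real number of absolute value at most $e^{\gamma m}$ is the total
curvature of a complete, asymptotically conical metric of positive sectional
curvature on $\R^m$. The proof analyzes the term at infinity in the
Gauss-Bonnet theorem. It also produces positively curved odd-dimensional
spheres whose first intrinsic volume is negative.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CV}, Cohn-Vossen showed that the Gauss-Bonnet theorem survives on
complete surfaces as an inequality. If $M$ is finitely connected and its
curvature is integrable, then
\[ \frac1{2\pi}\int_M K\,dA\le\chi(M). \]
The deficit is measured at infinity. For a surface with one conical end it is
the cone angle divided by $2\pi$. In even dimension $m$ the analogous statement
is
\begin{equation}\label{CVineq}
  \int_M\Pf\le\chi(M),
\end{equation}
where $\Pf$ is the Chern-Gauss-Bonnet integrand. Its integral is called the
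total curvature.

Some hypothesis is needed, since Dillen and K\"uhnel \cite{DK} found a
hypersurface of $\R^5$ that violates \eqref{CVineq}. The classical hypothesis is
nonnegative sectional curvature, under which $M$ is exhausted by compact convex
sets \cite{CG}. Poor \cite{Poor} and Walter \cite{Walter} proved \eqref{CVineq}
in this setting for $m=4$; see also \cite{GW}. On a convex hypersurface,
Chern's boundary integrand \cite{Chern45} is a nonnegative combination of
Pfaffians of the ambient curvature on subspaces of dimension at most $m-2$.
These are nonnegative on subspaces of dimension two and, by a result of Milnor
\cite{Chern55}, of dimension four. So, whenever the total curvature exists, the
same method gives \eqref{CVineq} for $m=6$, and it gives \eqref{CVineq} for all
$m$ if the curvature operator is nonnegative \cite{Walter}. The extension of
Cohn-Vossen's inequality to higher dimensions appears in Yau's list
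\cite[Problem 11]{Yau}.

The pointwise argument goes no further: Geroch \cite{Geroch} found a
six-dimensional curvature tensor with positive sectional curvature and negative
Pfaffian. This does not decide \eqref{CVineq}, which concerns an integral.
Indeed, Geroch's tensor occurs on complete positively curved six-manifolds, and
these satisfy the inequality. To our knowledge, it has remained open in every
even dimension $m\ge8$ whether nonnegative sectional curvature implies
\eqref{CVineq}. Here we show that it does not when $m$ is large.

Our starting point is Albin's treatment of the Gauss-Bonnet theorem on complete
manifolds \cite{Albin}. There the difference between the Euler characteristic
and the renormalized curvature integral is identified with the finite part of a
boundary integral. For a conical end this is an intrinsic invariant of the
cross-section at infinity. We regard it as a functional of the cross-section and
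show that positive curvature does not control its sign.

\subsection{Summary and statement of results}

A \emph{scattering metric} on the interior $M$ of a compact manifold with
boundary is one that has the form
\[ \frac{dx^2}{x^4}+\frac{h_x}{x^2} \]
near the boundary, where $x$ is a boundary defining function and $h_x$ is a
smooth family of metrics on $\partial M$. Such a metric is complete and is
asymptotic to the cone over $(\partial M,h_0)$. The formula of
\cite[\S7]{Albin} reads
\[ \int_M\Pf+P(\partial M,h_0)=\chi(M), \]
where $P$ is a linear combination of the invariants in Weyl's tube formula
\cite{Weyl}. In \S\ref{sec:bdy} we derive the case that we need. We write
$P(\partial M,\eps^2h)=\eps\B_\eps(h)$ and compute the first variation of
$\B_\eps$. In \S\ref{sec:glue} we show that boundaries of convex domains occur
as cross-sections at infinity.

\begin{proposition}\label{Intro1}
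Let $D$ be a closed ball of even dimension $m\ge4$ with a metric of nonnegative
sectional curvature. Suppose that $D$ carries a smooth function that has
positive definite Hessian and is constant on $\partial D$. Let $h$ and $\II$ be
the first and second fundamental forms of $\partial D$, and let $\eps>0$ satisfy
$\II>\eps h$. Then $\R^m$ has a scattering metric of positive sectional
curvature for which $\Pf$ is integrable and
\[ \int_{\R^m}\Pf=1-\eps\B_\eps(h). \]
\end{proposition}

It remains to find convex domains for which $\B_\eps$ is large and has either
sign. In \S\ref{sec:factor} we use Geroch's tensor to build a nonnegatively
curved manifold $Q\cong\R^6$ with
\[ \int_Q\Pf<1<\int_Q|\Pf|. \]
Both integrals are multiplicative under products, so on $Q^\ell$ there is an
exponentially large amount of cancellation. In \S\ref{sec:avg} we consider the
level sets of a convex function on $Q^\ell\times\R^k$. The cancellation keeps a
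weighted average of $\B_\eps$ over these level sets polynomially bounded. We
then perturb the function so that it follows the sign of the Pfaffian in all the
factors at once. The perturbation costs only a power of $\ell$, and it changes
the average by an exponentially large amount. The outcome, proved in
\S\ref{sec:main}, is the following.

\begin{theorem}\label{Intro2}
There are $\gamma>0$ and $m_0$ with the following property. Let $m\ge m_0$ be
even, $0\le\eps\le m^{-70}$, and $|v|\le e^{2\gamma m}$. Then there is an
$m$-dimensional ball $D$ as in Proposition \ref{Intro1} with
$\II>m^{-14}h$ and $\B_\eps(h)=v$.
\end{theorem}

Together these give our main result.

\begin{theorem}\label{Intro3}
There are $\gamma>0$ and $m_0$ such that, for every even $m\ge m_0$ and every
real $\kappa$ with $|\kappa|\le e^{\gamma m}$, there is a complete scattering
metric of positive sectional curvature on $\R^m$ for which $\Pf$ is integrable
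and
\[ \int_{\R^m}\Pf=\kappa. \]
In particular, the Cohn-Vossen inequality fails for positive sectional curvature
in all large even dimensions, and the total curvature can also be negative.
\end{theorem}

The number $\B_0(h)$ is a positive multiple of the integral of the highest
Lipschitz-Killing curvature of $h$, that is, of the first intrinsic volume. For
the boundary of a convex body in $\R^m$ it is proportional to the mean width. It
is positive whenever $h$ has positive sectional curvature and dimension three or
five.

\begin{corollary}\label{Intro4}
In every sufficiently large odd dimension, the sphere has a metric of positive
sectional curvature whose first intrinsic volume is negative.
\end{corollary}

\subsection{Other manifolds and other dimensions}

Let $\Sigma$ be a closed manifold of nonnegative sectional curvature with
$\chi(\Sigma)\ne0$. Products with the metrics of Theorem \ref{Intro3} have total
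curvature $\chi(\Sigma)\kappa$. Hence \eqref{CVineq} also fails on
$\Sigma\times\R^m$ for $m\ge m_0$ even.

The number $m_0$ given by the proof is very large, and we do not estimate it. We
do not decide whether \eqref{CVineq} holds in dimension eight, nor whether the
total curvature is bounded in each fixed dimension. Our examples also say
nothing about Hopf's problem on the sign of the Euler characteristic of closed
manifolds.

\subsection{Acknowledgements}

The reduction to a boundary term computed with double forms follows
\cite{Albin}; the curvature deficit of conical ends is also studied in
\cite{DK}. The algebraic input is Geroch's \cite{Geroch}; see also
\cite{Klembeck}. The variation formula is Lovelock's \cite{Lovelock}, and the
smoothing lemma is a known gluing principle \cite{Perelman,Kosovskii}. We
include short proofs of both. We use the Thom form of Mathai and Quillen
\cite{MQ}, and a Gaussian representation of Lipschitz-Killing curvatures of the
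kind found in \cite{AT}. Amplifying a small defect by taking products is the
familiar tensor power trick.

\section{The Boundary Term}\label{sec:bdy}

\subsection{Double forms}

We begin by fixing notation for double forms \cite{Kulkarni}. Let $(V,g)$ be a
Euclidean space of dimension $n$. A double form of degree $j$ is an element of
$\Lambda^jV^*\otimes\Lambda^jV^*$. With the product
$(a\otimes b)(a'\otimes b')=(a\wedge a')\otimes(b\wedge b')$, sums of double
forms make up a commutative algebra in which the elements of positive degree are
nilpotent. A bilinear form has degree one. A curvature tensor $R$ has degree
two, and we normalize it so that $R=g^2/2$ on the unit sphere.

Let $\tp{\omega}$ be the coefficient of $g^n/n!$ in $\omega$. It is
multiplicative over orthogonal direct sums. Given an orthonormal basis, let
$\|\omega\|$ be the sum of the absolute values of the coefficients of $\omega$.
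Then $|\tp{\omega}|\le\|\omega\|$ and
$\|\omega\omega'\|\le\|\omega\|\,\|\omega'\|$.

On a Riemannian manifold of even dimension $m$,
\[ \Pf=(2\pi)^{-m/2}\tp{e^R}\dvol. \]
Let $N$ be a hypersurface with unit conormal $\nu$, induced metric $h$, and
second fundamental form $\II$. The Gauss equation, and the relation between the
brackets on $N$ and on the ambient manifold, are
\begin{equation}\label{Gauss}
  R^h=R|_{TN}+\tfrac12\II^2,\qquad
  \tp{\omega|_{TN}}_N=\tp{(\nu\otimes\nu)\,\omega}.
\end{equation}
We take $\nu$ outward and give the boundary of a Euclidean ball positive $\II$.
Finally, if $A$ has degree one, possibly with complex coefficients, then a
comparison of power series gives
\begin{equation}\label{Gaussian}
  e^{A^2/2}=\frac1{\sqrt{2\pi}}\int_\R e^{-\lambda^2/2}\,e^{\lambda A}\,d\lambda.
\end{equation}

\subsection{The Gauss-Bonnet formula for a conical end}

For a closed Riemannian manifold $(N,h)$ of odd dimension $m-1$ and $\eps\ge0$,
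set
\begin{equation}\label{Bdef}
  \B_\eps(h)=(2\pi)^{-m/2}\int_0^1\int_N
  \tp{h\,e^{R^h-\eps^2\tau^2h^2/2}}\dvol_h\,d\tau .
\end{equation}

\begin{proposition}\label{Soft}
Let $M$ be the union of a compact $m$-manifold with boundary $N$ and the collar
$[0,\infty)\times N$. Suppose that for large $t$ its metric is $dt^2+w(t)^2h$,
with $w''\le0$ and $w'\to\eps\ge0$. Then $\Pf$ is integrable and
\[ \int_M\Pf=\chi(M)-\eps\B_\eps(h). \]
\end{proposition}

\begin{proof}
For any positive function $w$, the curvature of $dt^2+w^2h$ is
\begin{equation}\label{warp}
  R=-ww''\,(dt\otimes dt)\,h+w^2\bigl(R^h-\tfrac12(w')^2h^2\bigr).
\end{equation}
The integral of $\Pf$ over the slice $\{t\}\times N$ is therefore
$-w''\,T(w')\,dt$, where
\[ T(\sigma)=(2\pi)^{-m/2}\int_N\tp{h\,e^{R^h-\sigma^2h^2/2}}\dvol_h . \]
The same computation shows that the integral of $|\Pf|$ over the slice is
$O(|w''|)\,dt$, which is integrable.

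Now modify $w$ for large $t$ so that it is eventually constant. This adds
$\int_0^\eps T(\sigma)\,d\sigma=\eps\B_\eps(h)$ to the total curvature. The new
metric has a product end. Its total curvature is $\chi(M)$, by the
Chern-Gauss-Bonnet theorem on the double of a large truncation and because
$\chi(N)=0$.
\end{proof}

\begin{lemma}\label{Variation}
For a smooth family of metrics on $N$ with derivative $\dot h$,
\[ \dot\B_\eps=\tfrac12(2\pi)^{-m/2}\int_N
   \tp{\dot h\,e^{R^h-\eps^2h^2/2}}\dvol_h . \]
\end{lemma}

\begin{proof}
Let $j+2i=m-1$. Choose a local orthonormal coframe $\theta^a$, with connection
forms $\omega^{ab}$ and curvature forms $\Theta^{ab}$. Then
$\tp{h^j(R^h)^i}\dvol_h$ is a constant multiple of the alternating sum of the
wedge products of $j$ forms $\theta^a$ and $i$ forms $\Theta^{ab}$.

Vary the coframe by $\dot\theta^a=\frac12\sum_b\dot h_{ab}\theta^b$. Then
$\dot\omega$ is a tensor and $\dot\Theta=d^\nabla\dot\omega$. Since
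$d^\nabla\theta=0$ and $d^\nabla\Theta=0$, the terms containing $\dot\Theta$ add
up to an exact form. Hence the derivative of $\int\tp{h^j(R^h)^i}\dvol_h$ is
$\frac j2\int\tp{\dot h\,h^{j-1}(R^h)^i}\dvol_h$. Apply this to each term of
\[ \B_\eps(h)=(2\pi)^{-m/2}\sum_{q\ge0}\frac{(-\eps^2/2)^q}{q!\,(2q+1)}
   \int_N\tp{h^{2q+1}e^{R^h}}\dvol_h . \qedhere \]
\end{proof}

\section{Completion of Convex Domains}\label{sec:glue}

To prove Proposition \ref{Intro1} we attach a warped collar to $D$ and smooth
the seam. If the second fundamental form drops across the seam, the smoothing
adds positive curvature.

\begin{lemma}\label{Glue}
Let $N$ be closed of dimension at least two. Let $dt^2+h_t$ be a continuous
metric on $[-t_0,t_0]\times N$ that is smooth, with positive sectional
curvature, on each of the closed halves $t\le0$ and $t\ge0$. Put
$S_\pm=\frac12\partial_th_t|_{t=0\pm}$, and suppose that $J=S_--S_+$ is positive
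definite. Then there is a smooth metric of positive sectional curvature that
agrees with the given one near $t=\pm t_0$.
\end{lemma}

\begin{proof}
Let $\zeta\ge0$ be smooth, even, supported in $[-1,1]$, nonincreasing on
$[0,1]$, and of integral one. Set $\zeta_\delta(t)=\delta^{-1}\zeta(t/\delta)$,
and let $h^\delta$ be the convolution of $h_t$ with $\zeta_\delta$ in $t$.

On $\delta\le|t|\le t_0/2$ we have $h^\delta-h\to0$ uniformly in $C^2$. So the
curvature remains positive there for small $\delta$. It also remains positive
when we pass from $h^\delta$ back to $h$ with a fixed cutoff in
$t_0/4\le|t|\le t_0/2$.

For $|t|\le\delta$, put $\theta=\int_t^\infty\zeta_\delta$. Up to errors that
are $O(\delta)$ together with their derivatives along $N$, we have
$h^\delta_t=h_0$ and
\begin{align*}
  \tfrac12\partial_th^\delta&=\theta S_-+(1-\theta)S_+,\\
  \partial_t^2h^\delta&=\theta\,\partial_t^2h|_{0-}
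     +(1-\theta)\,\partial_t^2h|_{0+}-2\zeta_\delta J .
\end{align*}
Every plane is spanned by $X$ and $\cos a\,Y+\sin a\,\partial_t$, for some angle
$a$ and some $h_0$-orthonormal $X,Y\in TN$. By the Gauss, Codazzi and Riccati
equations, the curvature form on this pair is the sum of four terms:
\begin{itemize}
\item an intrinsic term;
\item a term linear in the tangential derivatives of $S=\frac12\partial_th$;
\item the term $-\frac12\sin^2a\,\partial_t^2h(X,X)$;
\item the quadratic term
$\sin^2a\,|SX|^2-\cos^2a\,\det(S|_{\mathrm{span}(X,Y)})$.
\end{itemize}
Let $K_\pm>0$ be its one-sided values at $t=0$. For the smoothed metric it
equals
\begin{multline*}
  \theta K_-+(1-\theta)K_+
  +\theta(1-\theta)\cos^2a\,\det(J|_{\mathrm{span}(X,Y)})\\
  +\sin^2a\,\bigl(\zeta_\delta J(X,X)-\theta(1-\theta)|JX|^2\bigr)+O(\delta).
\end{multline*}
By monotonicity of $\zeta$ we have
$\theta(1-\theta)\le\min(\theta,1-\theta)\le\delta\zeta_\delta(t)$. The last
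bracket is therefore nonnegative for small $\delta$, and the curvature is
positive.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Intro1}]
Let $g$ be the metric and $U$ the given function, normalized to vanish on
$N=\partial D$. The sectional curvature of $e^{-2\eta U}g$ on a $g$-orthonormal
pair $X,Y$ is
\[ e^{2\eta U}\bigl(K(X,Y)+\eta\nabla^2U(X,X)+\eta\nabla^2U(Y,Y)
   +O(\eta^2)\bigr). \]
This is positive for small $\eta>0$. The boundary metric is still $h$, and $\II$
changes by $O(\eta)$. Fix $\eta$ so small that $\II>(\eps+\eta)h$ for the new
metric. By the Gauss equation, the sectional curvature of $h$ exceeds
$(\eps+\eta)^2$.

On $[0,\infty)\times N$ take the metric $dt^2+w^2h$ with
\[ w(t)=1+\eps t+\frac{\eta t}{1+t}. \]
Here $w''<0$ and $\eps<w'\le\eps+\eta$, so this metric has positive sectional
curvature by \eqref{warp}. Attach it to $D$ along $N$, using Fermi coordinates.
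Since $J=\II-(\eps+\eta)h>0$, Lemma \ref{Glue} gives a smooth, complete,
positively curved metric on $\R^m$. It is a scattering metric with $x=1/t$ and
$h_0=\eps^2h$. Proposition \ref{Soft} gives its total curvature.
\end{proof}

\section{The Six-Dimensional Factor}\label{sec:factor}

We use two results from the literature. The first is algebraic.

\begin{theorem}[Geroch \cite{Geroch}]\label{Geroch}
There is an algebraic curvature tensor $G$ on Euclidean $\R^6$ whose sectional
curvatures are all positive and which satisfies $\tp{e^G}<0$.
\end{theorem}

The second concerns a function $u$ on a manifold of even dimension $d$. For
$\mu>0$ consider the signed measure
\begin{equation}\label{MQ}
  \sigma_\mu=(2\pi)^{-d/2}e^{-\mu^2|du|^2/2}\tp{e^{R+\mu\nabla^2u}}\dvol .
\end{equation}
It is the pull-back, by the section $\mu\nabla u$, of the closed Gaussian Thom
form of the tangent bundle \cite{MQ}, \cite[\S1.6]{BGV}. Moreover
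$\partial_\mu\sigma_\mu$ is the exterior derivative of a form equal to
$e^{-\mu^2|du|^2/2}$ times a polynomial in $\mu$, $du$, $\nabla^2u$ and $R$.

Suppose that the manifold is complete with polynomial volume growth, that $R$ is
bounded, and that $\nabla^2u$ lies between two positive multiples of $g$. Then
$|du|$ grows linearly, so by Stokes' theorem the total mass of $\sigma_\mu$ does
not depend on $\mu$. As $\mu\to\infty$ the measure concentrates at the unique
minimum of $u$, and Laplace's method gives
\begin{equation}\label{mass}
  \int d\sigma_\mu=1 .
\end{equation}

\begin{proposition}\label{Factor}
There are a complete manifold $(Q,g)\cong\R^6$ of nonnegative sectional
curvature, smooth functions $u\ge0$ and $\varphi_1$ on $Q$, and constants
$c,C>0$, with the following properties.
\begin{enumerate}
\item[(i)] The curvature is bounded, $cg\le\nabla^2u\le Cg$, and
$cu\le|du|^2\le Cu$. Also $\mathrm{vol}\{u\le b\}\le Cb^{3}$ for all $b>0$.
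\item[(ii)] For all $\mu>0$ and $\beta>0$,
\[ \Bigl|\int_Qe^{-\beta u}\,d\sigma_\mu\Bigr|\le1+C\beta . \]
\item[(iii)] The function $\varphi_1$ has compact support in
$\{\tp{e^R}\neq0\}$, satisfies $|\varphi_1|\le1$ and $\varphi_1\tp{e^R}\ge0$,
and
\[ \Lambda:=\int_Q\varphi_1\,\Pf>1 . \]
\end{enumerate}
\end{proposition}

\begin{proof}
We first place $G$ at a point of the unit sphere. For an algebraic curvature
tensor $T$, let $q_T(x)_{ab}=-\frac13\sum_{i,j} T_{aibj}x^ix^j$, with the
convention that $T_{abab}$ is a sectional curvature. The metric
$\delta_{ab}+q_T$ has curvature $T$ at the origin. In normal coordinates the
round metric is $g_{S}=\delta_{ab}+q_{T_0}+O(|x|^3)$, where $T_0$ has constant
curvature one.

Let $\xi=\xi_0(\eta\log(|x|/r_0))$, where $0\le\xi_0\le1$ is smooth, equal to
$1$ on $(-\infty,-1]$, and equal to $0$ on $[0,\infty)$. Then
$|x|^j|\partial^j\xi|=O(\eta)$ for $j=1,2$. The metric
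\[ g_1=g_S+\xi\,(q_G-q_{T_0}) \]
is round outside the ball $B=\{|x|\le r_0\}$. It differs from $g_S$ by $O(r_0)$
in $C^1$. On $B$ its curvature is $(1-\xi)T_0+\xi G+O(\eta+r_0)$, and at the
origin its curvature is $G$.

Fix $\eta$ and $r_0<\pi/4$ so small that $g_1$ has positive sectional curvature
and $1-\cos|x|$ has Hessian at least $g_1/2$ on $B$. Let $a$ be the mass of the
negative part of the Pfaffian of $g_1$. By Theorem \ref{Geroch}, $a>0$.

Next we add a narrow conical end. Put $\alpha=\min(a,\frac12)$. Choose a smooth
concave function $f$ with $f=\sin r$ on $[0,\pi/4]$ and $f'=\alpha$ for $r\ge1$.
On $\R^6$ let
\[ g_0=dr^2+f(r)^2g_{S^5},\qquad u(r)=\int_0^rf . \]
For $g_0$ we have $|du|=f$ and $\nabla^2u=f'g_0$, with $\alpha\le f'\le1$. By
\eqref{warp} the curvature operator of $g_0$ is diagonal and nonnegative. Let
$g$ equal $g_1$ on $B$ and $g_0$ elsewhere. Property (i) is then immediate.

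For (ii), let $\sigma^0_\mu$ be the measure \eqref{MQ} for $g_0$. It is
nonnegative, because $R$ and $\nabla^2u$ are diagonal with nonnegative entries.
By \eqref{mass} it is a probability measure. The difference
$\sigma_\mu-\sigma^0_\mu$ is supported in $B$ and has total mass zero. Its total
variation is at most $C(1+\mu)^6\int_Be^{-c\mu^2u}\dvol$, which is bounded
independently of $\mu$. Hence
\[ \Bigl|\int e^{-\beta u}\,d\sigma_\mu\Bigr|
  \le\int e^{-\beta u}\,d\sigma_\mu^0
  +\Bigl|\int_B(e^{-\beta u}-1)\,d(\sigma_\mu-\sigma^0_\mu)\Bigr|
  \le1+C\beta . \]

For (iii), Proposition \ref{Soft} gives
\[ \int_Q\Pf=1-\frac{15}8\int_0^\alpha(1-\tau^2)^2\,d\tau>1-2a . \]
Therefore $\int_Q|\Pf|=\int_Q\Pf+2a>1$. Take for $\varphi_1$ a sufficiently good
smooth approximation to the sign of $\tp{e^R}$, supported in a compact subset of
$\{\tp{e^R}\ne0\}$ and of the same sign as $\tp{e^R}$.
\end{proof}

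Euclidean space $\R^k$, with $k$ even and $u=|z|^2/2$, also satisfies (i), with
$b^{k/2}$ in place of $b^3$. It satisfies (ii) as well, since there $\sigma_\mu$
is a Gaussian probability measure.

\section{The Averaged Boundary Term}\label{sec:avg}

Fix the data of Proposition \ref{Factor}. From now on $m$ is a large even
integer, and $c,C$ denote positive constants that do not depend on $m$ or on the
parameters below. Write $m=6\ell+k$ with $k\in\{2,4,6\}$, and set
\[ W=Q^\ell\times\R^k,\qquad U(x,z)=\sum_{i=1}^\ell u(x_i)+\tfrac12|z|^2 . \]
The product metric on $W$, again denoted $g$, has nonnegative sectional
curvature. We fix
\begin{equation}\label{param}
  \rho=m^{10},\qquad\beta=\rho^{-2},\qquad s_0=m^{-3},\qquad
  0\le\eps\le m^{-70}.
\end{equation}
Choose a nonzero smooth function $0\le\varphi_0\le1$ with support in $(1,2)$,
and put
\[ \varphi(x,z)=\varphi_0(|z|/\rho)\prod_{i=1}^\ell\varphi_1(x_i),\qquad
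   U_s=U+s\varphi,\qquad|s|\le s_0 . \]
The product rule gives $|\varphi|+|d\varphi|+|\nabla^2\varphi|\le Cm^2$. So
$U_s-U$ and its first two derivatives are $O(1/m)$, and
\begin{equation}\label{convex}
  cg\le\nabla^2U_s\le Cg .
\end{equation}
Near the minimum of $U$ we have $U_s=U$. Hence $U_s$ is proper and has a single
critical point, where it vanishes. For $b>0$ the set $D_{s,b}=\{U_s\le b\}$ is
thus a smooth closed ball. The second fundamental form of its boundary
$N_{s,b}$ is the restriction of
\[ A=\nabla^2U_s/|dU_s| . \]
Write $\B(s,b)$ for the value of $\B_\eps$ on $N_{s,b}$. It is continuous in
$(s,b)$. We study the weighted average
\[ F(s)=\int_0^\infty e^{-\beta b}\,\B(s,b)\,db . \]
For fixed $m$, the integrand is bounded as $b\to0$. The next lemma gives
convergence at infinity.

\begin{lemma}\label{Levels}
On $N_{s,b}$ with $b\le m^{26}$ we have $\II>m^{-14}h$. Moreover
\[ \int_{m^{26}}^\infty e^{-\beta b}\,|\B(s,b)|\,db\le1 . \]
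\end{lemma}

\begin{proof}
If $b\le m^{26}$, then $|dU_s|\le Cm^{13}$ on $N_{s,b}$. The first claim follows
from \eqref{convex}.

On the support of $\varphi$ we have $U\le Cm+2\rho^2$. So $U_s=U$ near the
levels $b\ge m^{26}$. On these levels $\|R\|\le Cm$ and $\|A\|\le Cm^2$ in a
frame adapted to the product. By \eqref{Gauss}, the integrand in \eqref{Bdef} is
at most $e^{Cm^4}$ in absolute value. The coarea formula and Proposition
\ref{Factor}(i) now bound the integral by
\begin{align*}
  e^{Cm^4}\int_{U\ge m^{26}}e^{-\beta U}|dU|\dvol
  &\le e^{Cm^4-m^6/2}\int_We^{-\beta U/2}\,|dU|\dvol\\
  &\le e^{Cm^4-m^6/2}\,(C/\beta)^{m}.
\end{align*}
This is less than one for large $m$.
\end{proof}

\subsection{The unperturbed average}

The level sets of $U$ are not products. Averaging over the level, together with
the Gaussian formula \eqref{Gaussian}, restores the product structure.

\begin{proposition}\label{Base}
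$|F(0)|\le Cm^{142}$.
\end{proposition}

\begin{proof}
By \eqref{Gauss}, the integrand of \eqref{Bdef} on $N_{0,b}$ is
\[ \tp{(\nu\otimes\nu)\,g\,e^{R+A^2/2-\eps^2\tau^2g^2/2}},
   \qquad\nu=dU/|dU| . \]
Apply \eqref{Gaussian} to $i\eps\tau g$ and to $A$. In the latter case a change
of variable gives
\[ e^{A^2/2}=\frac{|dU|}{\sqrt{2\pi}}\int_\R
   e^{-\mu^2|dU|^2/2}\,e^{\mu\nabla^2U}\,d\mu . \]
The coarea formula supplies a second factor of $|dU|$. We obtain
\begin{equation}\label{F0}
  F(0)=\frac1{2\pi}\int_0^1\int_\R\int_\R e^{-\lambda^2/2}\,
  H(\mu,\eps\tau\lambda)\,d\mu\,d\lambda\,d\tau,
\end{equation}
where
\[ H(\mu,y)=(2\pi)^{-m/2}\int_We^{-\beta U-\mu^2|dU|^2/2}
   \tp{(dU\otimes dU)\,g\,e^{R+\mu\nabla^2U+iyg}}\dvol . \]
Since $m$ is even, $H(-\mu,-y)=H(\mu,y)$. So we may assume $\mu>0$.

Number the $\ell+1$ factors of $W$ by an index $p$. Let $u_p$, $g_p$, $R_p$ and
$d_p\le6$ be the function, metric, curvature and dimension of the $p$-th factor.
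For a double form $\omega$ on that factor, put
\[ I_p[\omega]=(2\pi)^{-d_p/2}\int e^{-\beta u_p-\mu^2|du_p|^2/2}
   \tp{\omega\,e^{R_p+\mu\nabla^2u_p+iyg_p}}\dvol . \]
Expand $g=\sum g_p$ and $dU\otimes dU=\sum du_p\otimes du_q$. A term with
$p\ne q$ contributes nothing to $H$, because it leaves the left and right
degrees in the $p$-th factor unequal. Hence
\begin{equation}\label{Hprod}
\begin{split}
  H={}&\sum_{p\ne q}I_p[du_p\otimes du_p]\,I_q[g_q]\prod_{r\ne p,q}I_r[1]\\
     &+\sum_pI_p[(du_p\otimes du_p)g_p]\prod_{r\ne p}I_r[1].
\end{split}
\end{equation}

We estimate these integrals, dropping the index $p$. Put $t=\beta+\mu^2$, so
that $t\ge\beta(1+\mu)^2/2$. Proposition \ref{Factor}(i) gives
$\beta u+\mu^2|du|^2/2\ge ctu$ and
\[ \int u^je^{-ctu}\dvol\le Ct^{-d/2-j}\qquad(j=0,1). \]
If $\omega$ has degree $n$, the bracket in $I[\omega]$ is at most
$C|\omega|(1+\mu+|y|)^{d-n}$. Therefore
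\begin{align*}
  |I[du\otimes du]|&\le C\beta^{-4}(1+|y|)^5(1+\mu)^{-3},\\
  |I[g]|&\le C\beta^{-3}(1+|y|)^5(1+\mu)^{-1},\\
  |I[(du\otimes du)g]|&\le C\beta^{-4}(1+|y|)^4(1+\mu)^{-4}.
\end{align*}
These bounds hold with absolute values inside the integrals. The corresponding
bound for $I[1]$ is $C\beta^{-3}(1+|y|)^6$. Together they justify the use of
Fubini's theorem in \eqref{F0}.

The factor $I[1]$ occurs about $\ell$ times in \eqref{Hprod}, so for it we need
to use cancellation. At $y=0$ it equals $\int e^{-\beta u}\,d\sigma_\mu$, and
$\partial_yI[1]=iI[g]$. By Proposition \ref{Factor}(ii),
\[ |I[1]|\le1+C\beta+C\beta^{-3}|y|(1+|y|)^5
   \le\exp\bigl(C\beta+C\beta^{-3}|y|\bigr). \]
Inserting these estimates in \eqref{Hprod} gives
\[ |H(\mu,y)|\le Cm^2\beta^{-7}(1+\mu)^{-4}
   \exp\bigl(Cm\beta+Cm\beta^{-3}|y|\bigr). \]
In \eqref{F0} we have $|y|\le\eps|\lambda|$. By \eqref{param}, $m\beta\le1$ and
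$m\beta^{-3}\eps\le1$. Hence $|F(0)|\le Cm^2\beta^{-7}=Cm^{142}$.
\end{proof}

\subsection{The variation of the average}

On the support of $\varphi$ the level sets are nearly products of a region of
$Q^\ell$ with a large round sphere. The first variation of $\B_\eps$ there is
governed by the Pfaffian of $Q^\ell$. We make this comparison pointwise, so that
the error is small relative to the main term.

\begin{proposition}\label{Slope}
$-F'(s)\ge c\Lambda^\ell$ for $|s|\le s_0$.
\end{proposition}

\begin{proof}
As $s$ varies, $N_{s,b}$ moves with outward normal speed $\psi=-\varphi/|dU_s|$.
Its metric thus has derivative $2\psi\,\II$. Only a compact interval of levels
in $(0,\infty)$ is affected. Lemma \ref{Variation}, \eqref{Gauss} and the coarea
formula give
\begin{equation}\label{Fprime}
  -F'(s)=(2\pi)^{-m/2}\int_We^{-\beta U_s}\,\varphi\,\tp{\Omega\,e^R}\dvol,
\end{equation}
where $\nu=dU_s/|dU_s|$ and
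\[ \Omega=(\nu\otimes\nu)\,A\,e^{(A^2-\eps^2g^2)/2}. \]

Fix a point in the support of $\varphi$, and an orthonormal frame adapted to the
product. Write $R=\sum_{i=1}^\ell R_i$ and $\Pi=\prod_{i=1}^\ell\tp{e^{R_i}}$,
each bracket being taken on its own factor. By Proposition \ref{Factor}(iii),
$|\tp{e^{R_i}}|\ge c$ for every $i$.

Let $\omega$ be a basis monomial of degree $j$. It involves at most $2j$ of the
factors $Q$. Up to sign, $\tp{\omega e^R}$ is a product of brackets over the
factors. Each factor $Q$ that is not involved contributes $\tp{e^{R_i}}$. Each
one that is involved contributes at most $C\le C'|\tp{e^{R_i}}|$ in absolute
value. By linearity, every double form $\omega$ of degree $j$ satisfies
\begin{equation}\label{touch}
  |\tp{\omega\,e^R}|\le C^j\,\|\omega\|\,|\Pi| .
\end{equation}
The curvature has no component along $\R^k$, so all the Euclidean indices must
be supplied by $\omega$. Thus $\tp{\omega e^R}=0$ if $j<k$, and
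$\tp{\omega e^R}=\tp{\omega|_{\R^k}}\,\Pi$ if $j=k$.

Let $\Omega_j$ be the part of $\Omega$ of degree $j$. It vanishes unless $j$ is
even. At our point $\rho\le|z|\le2\rho$, and $dU_s$ differs from $d(|z|^2/2)$ by
$O(\sqrt m)$. Hence $\|A\|\le Cm^2/\rho$. Also $\|\eps g\|\le m^2/\rho$ and
$\|\nu\otimes\nu\|\le m$, so that
\[ \|\Omega_j\|\le m\,(Cm^2/\rho)^{j-1}. \]
By \eqref{touch}, the terms with $j\ge k+2$ contribute to $\tp{\Omega e^R}$ at
most
\begin{equation}\label{error}
  Cm\,(m^2/\rho)^{k+1}|\Pi|\le Cm^{15}\rho^{-2}\,\rho^{1-k}|\Pi|
  =Cm^{-5}\rho^{1-k}|\Pi| .
\end{equation}

It remains to evaluate $\Omega_k$ on $\R^k$. Uniformly as $m\to\infty$, the
restriction of $\nu$ to $\R^k$ is $d|z|+o(1)$, the restriction of $|z|A$ is
$g+o(1)$, and $\eps|z|\to0$. With $n=(k-2)/2$, this gives
\[ \tp{\Omega_k|_{\R^k}}
   =|z|^{1-k}\Bigl(\frac{(k-1)!}{2^n\,n!}+o(1)\Bigr)\ge c\rho^{1-k}. \]
Since $\varphi\,\Pi\ge0$, it follows from this and \eqref{error} that
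\[ \varphi\,\tp{\Omega\,e^R}\ge c\rho^{1-k}\,\varphi_0(|z|/\rho)
   \prod_{i=1}^\ell\varphi_1(x_i)\tp{e^{R_i}} . \]
Finally, $\beta U_s\le C$ on the support of $\varphi$. Integrating in
\eqref{Fprime}, we find
$-F'(s)\ge c\rho^{1-k}\rho^k\Lambda^\ell\ge c\Lambda^\ell$.
\end{proof}

\section{The Total Curvature}\label{sec:main}

We now combine the polynomial bound for $F(0)$ with the exponential bound for
$F'$.

\begin{proof}[Proof of Theorem \ref{Intro2}]
Since $\Lambda>1$ and $\ell\ge m/6-1$, the number $\Lambda^\ell$ eventually
exceeds every power of $m$. Propositions \ref{Base} and \ref{Slope} therefore
give, for large $m$,
\[ F(-s_0)\ge cs_0\Lambda^\ell,\qquad F(s_0)\le-cs_0\Lambda^\ell . \]
By Lemma \ref{Levels}, these inequalities remain true, with a smaller $c$, when
the integral defining $F$ is restricted to $0<b\le m^{26}$. The weight
$e^{-\beta b}$ has integral $1/\beta$. So there are levels
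$b_\pm\in(0,m^{26}]$ with
\[ \B(-s_0,b_+)\ge c\beta s_0\Lambda^\ell,\qquad
   \B(s_0,b_-)\le-c\beta s_0\Lambda^\ell . \]

Set $\gamma=\frac1{14}\log\Lambda$. For large $m$,
\[ c\beta s_0\Lambda^\ell=cm^{-23}\Lambda^\ell\ge e^{2\gamma m}. \]
The function $\B$ is continuous on the connected set
$[-s_0,s_0]\times(0,m^{26}]$. It therefore takes every value $v$ with
$|v|\le e^{2\gamma m}$ at some point $(s,b)$ of this set. The ball $D=D_{s,b}$,
with the function $U_s$, has the required properties by \eqref{convex} and
Lemma \ref{Levels}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Intro3}]
Take $\eps=m^{-70}$ and $v=(1-\kappa)/\eps$. If $|\kappa|\le e^{\gamma m}$ and
$m$ is large, then $|v|\le e^{2\gamma m}$. Theorem \ref{Intro2} gives a ball
with $\II>m^{-14}h>\eps h$ and $\B_\eps(h)=v$. Proposition \ref{Intro1} then
gives a positively curved scattering metric on $\R^m$ with total curvature
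$1-\eps v=\kappa$. Since $\chi(\R^m)=1$, every $\kappa>1$ in this range violates
\eqref{CVineq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Intro4}]
Apply Theorem \ref{Intro2} with $\eps=0$ and $v=-1$. The boundary of $D$ is a
sphere of dimension $m-1$ with $\B_0(h)=-1$. It has positive sectional curvature
by the Gauss equation.
\end{proof}

\end{document}
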